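\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Cov}{\mathrm{Cov}_0}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title[Classifying algebraic matings]{Classifying algebraic matings: commensurable pairs and the period two barrier}
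\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an algebraic correspondence which mates a map with any other conformal dynamical system is, up to finite maps, either a single-valued map or a composition of two deleted covering correspondences. We assume that the iterates of the map have connected domains, and we assume nothing about the second system. As applications, a hyperbolic polynomial can be algebraically mated with a Fuchsian group along a cycle of bounded Fatou components if and only if the cycle has period one or two, and the conformal mating of a $(p,q,\infty)$-triangle group with a Blaschke product is algebraic if and only if the Blaschke product factors. The proof lets the Galois group of the correspondence act on a tree, and recovers from this action a second dynamical plane and a common lift of the two planes.
\end{abstract}

\maketitle
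\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In 1929, Fatou \cite{Fat29} proposed that limit sets of Kleinian groups and Julia sets of rational maps be studied together, inside a theory of iterated algebraic functions. The analogy was later organized into Sullivan's dictionary \cite{Sul85}. Bullett and Penrose \cite{BP94} found the first algebraic correspondences that act like a polynomial on one invariant set and like a group on the other. Many such \emph{matings} have been constructed since; see the survey \cite{LM25}.

Most recent constructions begin by gluing a polynomial to a circle map that encodes the group. The result is a partially defined meromorphic map $F$, the \emph{conformal mating}. One must then prove that $F$ is algebraic. Three mechanisms are known to force this.

\begin{enumerate}[leftmargin=8mm]
\item \textbf{A rational map:} If the circle map is a Blaschke product, then $F$ is defined on the whole sphere.
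\item \textbf{An involution:} If $F$ is an involution on the boundary of its domain, then welding two copies of the domain produces a correspondence $J\circ\Cov^P$, where $J$ is an involution and $\Cov^P$ is the deleted covering correspondence of a map $P$ \cite{MM25,LLM24,MV25}.
\item \textbf{A commensurable pair:} Luo, Mj and Mukherjee \cite{LMM26a} write $F=f_{2,1}\circ f_{1,2}$, where the two factors pass back and forth between two spheres. Welding their domains produces a common lift of $f_{2,1}\circ f_{1,2}$ and $f_{1,2}\circ f_{2,1}$, of the form $\Cov^P\circ\Cov^Q$. Bullett, Lomonaco and Ratis Laude \cite{BLR26} construct matings of this form by quasiconformal surgery. The second mechanism is the case of a factor of degree two.
\end{enumerate}

One might expect the list to continue, with three or more spheres or with other kinds of gluing. On the other hand, algebraicity can fail. In \cite{LMM26b}, Luo, Mj and Mukherjee mate almost all Fuchsian lattices with polynomials, and prove that the result is transcendental when the lattice is uniform or has positive genus. This leaves the problem of describing all algebraic matings. The problem is implicit in \cite{LMM26b} and in the observation of \cite[\S 5.3]{LM25} that most known matings have the form $J\circ\Cov^P$. The earlier classification results known to us, those of \cite{BP94} and \cite[Theorem~B]{BLR26}, fix both the group and the bidegree in advance.

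We prove that the list is complete. The idea of \cite{LMM26a} is that a mating should be studied together with a commensurable partner on a second surface. We show that this partner always exists, and we construct it from the correspondence.

Section~\ref{background_sec} defines algebraic matings and recalls the construction of \cite{LMM26a}. In Section~\ref{galois_sec}, we study the Galois group of a generic grand orbit, a device due to Krishnamoorthy \cite{Kri18}. Analytic continuation near the filled Julia set gives a cocompact subgroup that fixes an end of the orbit. In Section~\ref{structure_sec}, we use a theorem of Mosher, Sageev and Whyte \cite{MSW03} to make the Galois group act on a tree. Unless the whole group fixes an end, this tree has one orbit of edges. This step is a form of a known principle for groups acting on trees \cite{BM00,CCMT15}, and we include the short argument. The two vertices of an edge then give the two dynamical planes, and the edge gives their common lift.

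\begin{mainthm}
Let $(\fC,F)$ be an algebraic mating of degree $d$ on a compact Riemann surface $S$, in the sense of Definition~\ref{mating_def}. Then there are an integer $k\geq1$ and a non-constant holomorphic map $\pi:S\to Y_1$ onto a compact Riemann surface for which one of the following holds.
\begin{enumerate}[leftmargin=10mm]
\item[\textup{(R)}] There is a holomorphic map $R:Y_1\to Y_1$ with $d=(\deg R)^k$. All but countably many grand orbits of $\fC$ are preimages under $\pi$ of grand orbits of $R$. For some $i\geq 0$, the map $R^i\circ\pi$ semiconjugates $F$ to $R^k$.
\item[\textup{(C)}] There are holomorphic maps $P:X\to Y_1$ and $Q:X\to Y_2$ of compact Riemann surfaces, of degrees $p,q\geq2$, with $d=((p-1)(q-1))^k$. All but countably many grand orbits of $\fC$ have the form $\pi^{-1}(P(\mathcal X))$, where $\mathcal X$ is an orbit of the pair $(P,Q)$. A non-constant holomorphic map $\chi$, defined on the domain of an iterate of $F$, satisfies
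\[
\chi(F(z))\in\big(\Cov^P\circ\Cov^Q\big)^k(\chi(z)).
\]
\end{enumerate}
Suppose that \textup{(C)} holds, that the mating is exact, and that $F$ is a proper self-map of a conformal disk $U$. Then $k=1$. Moreover, there are conformal disks $U_j\subset Y_j$ and proper maps $f_{1,2}:U_1\to U_2$, $f_{2,1}:U_2\to U_1$ of degrees $q-1$, $p-1$, which are branches of $Q\circ P^{-1}$ and $P\circ Q^{-1}$, such that $F$ is shift equivalent to $f_{2,1}\circ f_{1,2}$.
\end{mainthm}

If $d$ is prime and (C) holds, then $k=1$ and $\{p,q\}=\{2,d+1\}$. Thus in prime degree the Bullett--Penrose form $J\circ\Cov$ is the only alternative to a single-valued map.

We give two applications. In \cite{MV25}, fixed basins of critically fixed polynomials are replaced by Fuchsian groups. Section~\ref{period_sec} decides which periodic basins can be replaced.

\begin{thmx}\label{period_thm}
Let $f$ be a hyperbolic polynomial with connected Julia set. Then $f$ can be algebraically mated with a non-elementary Fuchsian group along a given cycle of bounded Fatou components if and only if the cycle has period one or two. For period two, one can use the $(d_1+1,d_2+1,\infty)$-triangle group, where $d_1,d_2$ are the degrees of $f$ on the two components.
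\end{thmx}

For example, the bounded basin of the basilica can be replaced by the modular group, while those of the rabbit and the airplane cannot be replaced by any lattice.

The obstructions in \cite{LMM26b} depend only on the group. Section~\ref{factor_sec} shows that in genus zero the map matters too.

\begin{thmx}\label{factor_thm}
Let $p,q\geq3$, and let $A_1$ be the circle map associated with the $(p,q,\infty)$-triangle group in \cite{LMM26a}. Let $B$ be a Blaschke product of degree $(p-1)(q-1)$ with an attracting fixed point in $\D$. A conformal mating of $A_1$ and $B$ is algebraic if and only if $B=\beta_{2,1}\circ\beta_{1,2}$ for Blaschke products with $\deg\beta_{1,2}=q-1$.
\end{thmx}

The ``if'' direction is the main theorem of \cite{LMM26a}. By the converse, these matings are transcendental for generic $B$.

\section{Algebraic matings and commensurable pairs}\label{background_sec}

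\subsection{Algebraic matings}

All compact Riemann surfaces below are connected. A \emph{correspondence} on $S$ is an algebraic curve $\fC\subset S\times S$ without horizontal or vertical components. A \emph{step} leads from $z$ to $w$ if $(z,w)$ or $(w,z)$ lies in $\fC$. The \emph{grand orbit} of $z$ is the set of points reached from $z$ in finitely many steps.

For a non-constant holomorphic map $P$ on a compact Riemann surface $X$, the correspondence $\Cov^P$ is the curve $P(x)=P(x')$ with the diagonal component removed. An \emph{orbit of the pair} $(P,Q)$ is a class of the equivalence relation on $X$ generated by $P(x)=P(x')$ and $Q(x)=Q(x')$.

\begin{defn}\label{mating_def}
Let $W_1\subset W_0$ be domains in $S$, and let $F:W_1\to W_0$ be a proper holomorphic map of degree $d\geq2$. Put $W_m:=F^{-m}(W_0)$ and $K:=\bigcap_m W_m$. The pair $(\fC,F)$ is an \emph{algebraic mating} if the following hold.
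\begin{enumerate}[leftmargin=8mm]
\item \textbf{Branch:} The graph of $F$ is contained in $\fC$.
\item \textbf{Connectedness:} Every $W_m$ is connected, and $K$ is uncountable.
\item \textbf{No rogue branches:} There is $N\geq0$ such that, for all but countably many $z\in K$, every point in the grand orbit of $z$ under $\fC$ is at most $N$ steps from the grand orbit of $z$ under $F$.
\end{enumerate}
The mating is \emph{exact} if one can take $N=0$.
\end{defn}

The third condition says that the dynamics of $\fC$ over $K$ is that of $F$, up to finitely many extra copies of $K$. It is what distinguishes a mating from an arbitrary algebraic function with a polynomial-like restriction. With $N=0$, it is the description of the non-escaping dynamics in \cite[Theorem~C(ii)]{LMM26b}. The correspondences of \cite{BP94,BLR26,LMM26a}, whose limit sets consist of two filled Julia sets, satisfy it with $N=1$.

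The second condition holds when $W_0=W_1$, so it covers every mating with a Blaschke product. It also holds for a polynomial-like branch with connected Julia set, and for a pinched polynomial-like branch whose critical orbits stay in $W_0$.

Two proper maps $F:U\to U$ and $F':U'\to U'$ are \emph{shift equivalent} if there are proper maps $C:U\to U'$, $D:U'\to U$ and an integer $i\geq0$ with $C\circ F=F'\circ C$ and $D\circ C=F^i$.

\subsection{Circle maps of triangle groups}\label{triangle_subsec}

We recall the construction of \cite[\S4.1]{LMM26a}, allowing one of the orders to be two. Let $p,q\geq2$ with $(p,q)\neq(2,2)$, and let
\[
\Gamma=\langle a\rangle*\langle b\rangle\cong\Z/p*\Z/q
\]
be the $(p,q,\infty)$-triangle group. The rotations $a$ and $b$ preserve an ideal $p$-gon $\Pi_1$ and an ideal $q$-gon $\Pi_2$ that meet along a common side $I$. A $2$-gon is the geodesic $I$ itself. Let $\mathscr H_1,\mathscr H_2$ be the open half-planes bounded by $I$, labelled so that $\Pi_j\subset\overline{\mathscr H_j}$.

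Let $\theta_1,\theta_2:\overline\D\to\overline\D$ be the quotient maps by $\langle a\rangle$ and $\langle b\rangle$, normalized to send the endpoints of $I$ to $1$. Put $\cH_j:=\theta_j(\Pi_j)$. Then $\theta_1$ maps $\mathscr H_2$ conformally onto $\D-\cH_1$, and $\theta_2$ maps $\mathscr H_1$ conformally onto $\D-\cH_2$. Define
\[
\tau_{1,2}:=\theta_2\circ(\theta_1|_{\mathscr H_2})^{-1},\qquad
\tau_{2,1}:=\theta_1\circ(\theta_2|_{\mathscr H_1})^{-1},\qquad
A_1:=\tau_{2,1}\circ\tau_{1,2}.
\]
On the circle, $\tau_{1,2}$ and $\tau_{2,1}$ are coverings of degrees $q-1$ and $p-1$.

For $p,q\geq3$, let $T_\Gamma$ be the tree whose vertices are the translates of $\Pi_1$ and $\Pi_2$, two of them being adjacent when they share a side. It is the Bass--Serre tree of $\Gamma$. We label the map $\theta_j\circ g$, $g\in\Gamma$, by the vertex $g^{-1}\Pi_j$. A point $\zeta\in\mathbb S^1$ that is not a cusp determines an end of $T_\Gamma$.

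\begin{lem}\label{coding_lem}
Near $\zeta$, post-composition with $\tau_{1,2}$ or $\tau_{2,1}$, as appropriate, moves the label of $\theta_j\circ g$ one edge towards $\zeta$.
\end{lem}
\begin{proof}
Take $j=1$. Replacing $g$ by $a^ig$, we may assume that $g\zeta\in\partial\mathscr H_2$. Then $\tau_{1,2}\circ\theta_1\circ g=\theta_2\circ g$ near $\zeta$, and $g^{-1}\Pi_2$ is the neighbor of $g^{-1}\Pi_1$ across the side facing $\zeta$. The case $j=2$ is symmetric.
\end{proof}

\begin{lem}\label{david_lem}
Let $\beta_{1,2},\beta_{2,1}$ be Blaschke products of degrees $q-1$, $p-1$ that fix $0$ and $1$. Then there are circle homeomorphisms $\psi_1,\psi_2$, which extend to David homeomorphisms of $\D$, such that
\[
\psi_2\circ\beta_{1,2}=\tau_{1,2}\circ\psi_1\quad\text{and}\quad\psi_1\circ\beta_{2,1}=\tau_{2,1}\circ\psi_2\quad\text{on }\mathbb S^1.
\]
\end{lem}
\begin{proof}
For $p,q\geq3$, this is \cite[Lemma~4.1]{LMM26a}. By symmetry it remains to treat $q=2$. Then $A_1=\theta_1\circ b\circ(\theta_1|_{\mathscr H_2})^{-1}$ is the factor Bowen--Series map of a Hecke group, and the conjugacy from $z^{p-1}$ to $A_1$ has a David extension \cite[Lemma~3.4]{MM25}. Let $\psi_1$ be its composition with the quasisymmetric conjugacy from $\beta_{2,1}\circ\beta_{1,2}$ to $z^{p-1}$. Put $\psi_2:=\tau_{1,2}\circ\psi_1\circ\beta_{1,2}^{-1}$, and note that $\tau_{1,2}$ is a bi-Lipschitz circle homeomorphism. David homeomorphisms of $\D$ are stable under composition on either side with quasiconformal ones \cite[\S2]{LMMN}, so both maps have David extensions.
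\end{proof}

\subsection{Commensurable matings}\label{commensurable_subsec}

A \emph{conformal mating} of $A_1$ with a Blaschke product $B$ consists of a Jordan curve $\Lambda$ with complementary components $U^\pm$ and a continuous map $F$, meromorphic in the interior of its domain. On $\overline{U^-}$, the map $F$ is conformally conjugate to $B$. On the side of $U^+$, it equals $\Psi\circ A_1\circ\Psi^{-1}$ for a conformal isomorphism $\Psi:\D\to U^+$. In particular, $F$ is holomorphic and locally injective near all but finitely many points of $\Lambda$.

\begin{theorem}[{\cite[Propositions~4.2 and~4.8]{LMM26a}}]\label{lmm_thm}
Let $p,q\geq3$, and let $B=\beta_{2,1}\circ\beta_{1,2}$ be as in Lemma~\ref{david_lem}. There is a conformal mating $F$ of $A_1$ and $B$, gluing the fixed points at $1$, for which $\Lambda$ is conformally removable. It factors as $f_{2,1}\circ f_{1,2}$, where $f_{1,2}$ and $f_{2,1}$ are branches of $Q\circ P^{-1}$ and $P\circ Q^{-1}$ for rational maps $P,Q$ of degrees $p,q$.
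\end{theorem}

\section{What can analytic continuation do to a mating?}\label{galois_sec}

Throughout this section and the next, $(\fC,F)$ is an algebraic mating of degree $d$.

\subsection{The Galois group of a generic orbit}

The grand orbit relation of $\fC$ is a countable union of irreducible curves in $S\times S$. Consider their singular points, their pairwise intersections, and the ramification points of their projections. Call $z\in S$ \emph{generic} if its grand orbit contains no coordinate of any of these points. All but countably many points are generic. Hence any two generic points of a domain are joined in that domain by a path of generic points, and \emph{all paths below are of this kind}.

Fix a generic $z_0\in K$ that satisfies Definition~\ref{mating_def}(3). Each point of its grand orbit is the value at $z_0$ of a unique germ $\xi$ of a branch of one of the above curves. These germs are univalent, and they can be continued along every path. Let $\cO$ be the set of these germs, and let $o\in\cO$ be the identity. We join two germs by an edge when their values are one step apart. This makes $\cO$ a connected, locally finite graph.

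Let $L$ be the field of meromorphic germs at $z_0$ generated by all $u\circ\xi$, with $u\in\C(S)$ and $\xi\in\cO$. Let $G$ be the group of $\C$-automorphisms of $L$ that permute the embeddings $u\mapsto u\circ\xi$. It acts faithfully on $\cO$, and we give it the topology of pointwise convergence. We write stabilizers as subscripts.

A path $\gamma$ from $z_0$ to $\xi(z_0)$, with $\xi\in\cO$, defines an element $\sigma_\gamma\in G$ by
\begin{equation}\label{sigma_eqn}
\sigma_\gamma(\varphi):=(\gamma_*\varphi)\circ\xi,
\end{equation}
where $\gamma_*$ denotes analytic continuation. Note that $\sigma_\gamma o=\xi$. Continuation along a path also transports $\cO$, $L$ and $G$ to any other generic base point.

\begin{lem}[cf.\ \cite{Kri18}]\label{galois_lem}
The group $G$ acts transitively on $\cO$ by graph automorphisms, and $G_o=\mathrm{Gal}(L/\C(S))$ is compact and open. If $H\leq G$ is compact and open, then $L^H$ is the function field of a compact Riemann surface and $\mathrm{Gal}(L/L^H)=H$.
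\end{lem}
\begin{proof}
The neighbors of $\xi$ are all the solutions $\eta$, over an algebraic closure of $L$, of the relation $(\xi,\eta)\in\fC\cup\fC^{-1}$. Indeed, over a generic point every solution is represented by a germ. So $G$ preserves adjacency, and every embedding of $L$ into its algebraic closure over $\C(S)$ permutes each ball around $o$. Thus $L/\C(S)$ is Galois with group $G_o$. Transitivity follows from \eqref{sigma_eqn}.

Given $H$, choose an open normal subgroup $H'$ of $H$ contained in $G_o$. Then $L^{H'}$ is a finite extension of $\C(S)$, and the finite group $H/H'$ acts faithfully on it. The last assertion follows from Artin's theorem on fixed fields.
\end{proof}

\subsection{Continuation near the non-escaping set}

Let $\cO_F\subset\cO$ correspond to the grand orbit of $z_0$ under $F$, and define $\Phi:\cO_F\to\cO_F$ by $\Phi(\xi):=F\circ\xi$. The map $\Phi$ is $d$-to-one. It has no periodic point, since no iterate of $F$ is the identity. Joining each $\xi$ to $\Phi(\xi)$ therefore makes $\cO_F$ a $(d+1)$-regular tree $T_F$, with a distinguished end $\lim_m\Phi^mo$. Define $\hgt:\cO_F\to\Z$ by $\hgt(o)=0$ and $\hgt\circ\Phi=\hgt+1$.

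Let $E\leq G$ be the closed subgroup of elements that preserve $\cO_F$ and commute with $\Phi$. It fixes the distinguished end.

\begin{lem}\label{continuation_lem}
Let $\xi\in\cO_F$, and let $\gamma_m\subset W_m$ be paths from $z_0$ to $\xi(z_0)$. Then every subsequence of $(\sigma_{\gamma_m})$ accumulates at an element of $E$ that sends $o$ to $\xi$. In particular, $E$ is transitive on $\cO_F$. If $W_0=W_1$, then each $\sigma_{\gamma_m}$ already lies in $E$.
\end{lem}
\begin{proof}
Let $\eta\in\cO_F$, say $F^i\circ\eta=F^j$, and let $m>j$. The path $F^j\circ\gamma_m$ lies in $W_{m-j}$. As we continue $\eta$ along $\gamma_m$, its value traces a lift of this path under the proper map $F^i:W_{m-j+i}\to W_{m-j}$. So it stays in $W_1$. It follows that $\sigma_{\gamma_m}\eta\in\cO_F$ and that $\sigma_{\gamma_m}\Phi\eta=\Phi\sigma_{\gamma_m}\eta$. If $W_0=W_1$, no restriction on $m$ is needed.

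The elements $\sigma_{\gamma_m}$ lie in a single coset of the compact group $G_o$. Any accumulation point maps $\cO_F$ injectively into itself and commutes with $\Phi$. It is bijective between fibers of $\Phi$, so it maps $\cO_F$ onto itself.
\end{proof}

\begin{lem}\label{qi_lem}
The group $E$ has finitely many orbits on $\cO$, and the inclusion $T_F\to\cO$ is a quasi-isometry.
\end{lem}
\begin{proof}
Every vertex of $\cO$ is within distance $N$ of $\cO_F$, and $E$ is transitive on $\cO_F$. This gives the first claim. Edges of $T_F$ are edges of $\cO$. Conversely, a path of length $r$ in $\cO$ with endpoints in $\cO_F$ is shadowed by a chain of $r+1$ vertices of $\cO_F$, with consecutive vertices at most $2N+1$ apart. Such pairs of vertices fall into finitely many $E$-orbits, so their distance in $T_F$ is bounded.
\end{proof}

\section{Recovering the commensurable pair}\label{structure_sec}

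\subsection{An invariant tree}

The group $G$ need not preserve $T_F$. We replace $T_F$ by a tree that $G$ does preserve. A tree is \emph{bushy} if each point is within a bounded distance of a vertex whose complement has at least three unbounded components.

\begin{theorem}[{\cite[Theorem~1]{MSW03}}]\label{msw_thm}
A cobounded quasi-action of a group on a bushy tree of bounded valence is quasiconjugate to an isometric action on a bushy tree of bounded valence.
\end{theorem}

\begin{prop}\label{tree_prop}
The group $G$ acts on a tree $T$ of bounded valence, with all valences at least three and with compact open vertex stabilizers. There is a coarsely equivariant quasi-isometry $\cO\to T$.
\end{prop}
\begin{proof}
By Lemma~\ref{qi_lem} and Theorem~\ref{msw_thm}, there are a tree $T$ with a $G$-action and a quasi-isometry $\iota:\cO\to T$ that is equivariant up to an error $c$. We pass to the union of all lines in $T$ and suppress the vertices of valence two.

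Let $v$ be a vertex. Choose $\xi_1,\xi_2,\xi_3\in\cO$ whose images lie in three different directions from $v$, at distance greater than $c$. An element fixing these germs fixes the median $v$ of their images. So $G_v$ is open. It moves $o$ a bounded distance, so it lies in finitely many cosets of $G_o$, and is compact.
\end{proof}

By Lemma~\ref{qi_lem}, the group $E$ acts cocompactly on $T$. It fixes the end $\omega$ that corresponds to the distinguished end of $T_F$.

\begin{lem}\label{successor_lem}
Let a group $H$ act cocompactly on a locally finite tree without leaves, fixing an end. Let $s$ send each vertex to its neighbor in the direction of that end. Then $s$ cyclically permutes the $H$-orbits of vertices, and $H_v$ is transitive on $s^{-m}(v)$ for all $v$ and $m$.
\end{lem}
\begin{proof}
The map $s$ is onto and commutes with $H$. So it induces a permutation of the finite set of orbits. This permutation is cyclic because the tree is connected. Thus two vertices of $s^{-m}(v)$ lie in the same orbit, and an element taking one to the other fixes $v$.
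\end{proof}

\begin{prop}\label{dichotomy_prop}
Either $G$ fixes $\omega$, or $G$ is transitive on the edges of $T$.
\end{prop}
\begin{proof}
Any two ends other than $\omega$ lie below a common vertex $v$. The compact group $E_v$ is transitive on each $s^{-m}(v)$, and hence on the ends below $v$. So $E$ is transitive on $\partial T-\{\omega\}$.

Suppose that $G$ moves $\omega$. Then $G$ is transitive on $\partial T$, so every end is fixed by a conjugate of $E$. Let $e$ be an edge at a vertex $v$, and apply Lemma~\ref{successor_lem} to an end in the direction of $e$. We see that $G_v\cap G_e$ is transitive on the other edges at $v$. There are at least three edges at $v$, so $G_v$ is transitive on all of them. This holds at every vertex, and $T$ is connected.
\end{proof}

If $G$ inverts an edge, we subdivide all edges once. Then one of the following holds.
\begin{enumerate}[leftmargin=10mm]
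\item[(R)] The group $G$ fixes $\omega$.
\item[(C)] The group $G$ has one orbit of edges and two orbits of vertices, which are the classes of the bipartition of $T$.
\end{enumerate}

In both cases the compact group $G_o$ fixes a vertex $v_0$. Define $v:\cO\to T$ by $v(\sigma o):=\sigma v_0$. This is an equivariant quasi-isometry onto the orbit $Gv_0$. From now on $s$ points towards $\omega$. Put $v_m:=s^m(v_0)$ and $e_m:=[v_m,v_{m+1}]$. The group $E_o$ fixes $v_0$ and $\omega$, so it fixes every $v_m$. Define the \emph{level} $\lambda$ on vertices by $\lambda(v_0)=0$ and $\lambda\circ s=\lambda+1$.

Choose $t\in E$ with $to=\Phi o$. Then $t^mo=\Phi^mo$, so $t^mv_0\to\omega$. Hence $t$ is a translation towards $\omega$, and there are $\ell\geq1$ and $m_0$ such that $tv_m=v_{m+\ell}$ for all $m\geq m_0$.

The last part of the next lemma says that analytic continuation either preserves the direction of time or exactly reverses it.

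\begin{lem}\label{time_lem}
\begin{enumerate}[leftmargin=8mm]
\item We have $\lambda(v(\xi))=\ell\hgt(\xi)$ for all $\xi\in\cO_F$.
\item We have $d=\#s^{-\ell}(v_{m+\ell})$ for all $m\geq m_0$.
\item Suppose that the mating is exact, and that $\sigma\in G$ moves $\omega$. Then $\hgt(\sigma\Phi^{m+1}o)=\hgt(\sigma\Phi^mo)-1$ for all large $m$.
\end{enumerate}
\end{lem}
\begin{proof}
1) Each element of $E$ shifts $\hgt$ by a constant and $\lambda$ by a constant. For $t$, these constants are $1$ and $\ell$. An element that preserves $\hgt$ fixes $\Phi^mo$ for large $m$. It then fixes a vertex of $T$, and so preserves $\lambda$. The claim follows since $E$ is transitive on $\cO_F$.

2) By transitivity, $d=[tE_ot^{-1}:E_o]$. By Lemma~\ref{successor_lem}, the other number equals $[tE_{v_m}t^{-1}:E_{v_m}]$. Both indices are the factor by which conjugation by $t$ scales the Haar measure of $E$.

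3) The vertices $v(\sigma\Phi^mo)=\sigma t^mv_0$ lie at a constant distance from the axis of $\sigma t\sigma^{-1}$. Their projections to this axis move towards $\sigma\omega\neq\omega$ in steps of length $\ell$. So their level eventually drops by $\ell$ at each step. Now apply (1).
\end{proof}

\subsection{The two planes and their common lift}\label{planes_subsec}

Let $Y_1$ be the compact Riemann surface with function field $L^{G_{v_0}}$. Since $G_o\leq G_{v_0}$, we obtain a map $\pi:S\to Y_1$ of degree $[G_{v_0}:G_o]$.

Let $v=\sigma v_0$. The restriction of $\sigma$ to $\C(Y_1)$ depends only on $v$, and defines a non-constant germ $y_v:(S,z_0)\to Y_1$. By Lemma~\ref{galois_lem}, different vertices give different germs. We have $\pi\circ\xi=y_{v(\xi)}$, and each fiber of the map $v$ has $\deg\pi$ elements. Hence
\begin{equation}\label{saturation_eqn}
\cO\text{ is the set of all lifts under }\pi\text{ of the germs }y_v,\ v\in Gv_0.
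\end{equation}

In case (C), we call $v_0$ a vertex of type $1$ and $v_1$ a vertex of type $2$. Let $p$ and $q$ be their valences. Let $Y_2$ and $X$ have function fields $L^{G_{v_1}}$ and $L^{G_{e_0}}$. The inclusions of $G_{e_0}$ in $G_{v_0}$ and $G_{v_1}$ give maps
\[
P:X\to Y_1,\qquad Q:X\to Y_2
\]
of degrees $p$ and $q$. As above, each vertex $w$ of type $2$ defines a germ $y_w$ into $Y_2$, and each edge $e$ defines a germ $x_e$ into $X$. Different edges give different germs. If $e=[v,w]$ with $v$ of type $1$, then
\begin{equation}\label{edge_eqn}
P\circ x_e=y_v,\qquad Q\circ x_e=y_w.
\end{equation}
By counting, the edges at a vertex account for all lifts of its germ. Finally, by \eqref{sigma_eqn},
\begin{equation}\label{equivariance_eqn}
(\gamma_*x_e)\circ\xi=x_{\sigma_\gamma e},\qquad(\gamma_*y_v)\circ\xi=y_{\sigma_\gamma v}.
\end{equation}

\begin{lem}\label{extension_lem}
In case \textup{(C)}, each germ $x_{e_m}$ extends to a holomorphic map on $W_M$ for some $M$. For $m\geq m_0$, the extension satisfies $x_{e_m}\circ F=x_{e_{m+\ell}}$.
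\end{lem}
\begin{proof}
Suppose that for every $M$ some loop $\gamma_M\subset W_M$ had $\sigma_{\gamma_M}e_m\neq e_m$. The subgroup $G_{e_m}$ is open. So Lemma~\ref{continuation_lem} would give an element of $E_o$ that moves $e_m$, which is impossible. By \eqref{equivariance_eqn}, the algebraic function $x_{e_m}$ therefore has no monodromy in $W_M$ for large $M$. It thus extends holomorphically to $W_M$.

Now take paths $\gamma_M\subset W_M$ from $z_0$ to $F(z_0)$. The elements $\sigma_{\gamma_M}$ accumulate in $tE_o$. Hence $\sigma_{\gamma_M}e_m=te_m=e_{m+\ell}$ for infinitely many $M$, and \eqref{equivariance_eqn} gives the functional equation.
\end{proof}

\subsection{The structure of algebraic matings}

\begin{proof}[Proof of the Main Theorem]
\noindent\textbf{Case (R).} Let $r$ be the number of $G$-orbits of vertices. By Lemma~\ref{successor_lem}, the set $Gv_0$ is a single grand orbit of $s^r$, and $\ell=kr$ for some $k$. Since $G_{v_0}\leq G_{v_r}$, we have $y_{v_r}=R\circ y_{v_0}$ for a holomorphic map $R:Y_1\to Y_1$. Its degree is $[G_{v_r}:G_{v_0}]=\#s^{-r}(v_r)$.

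By equivariance, $R\circ y_v=y_{s^r(v)}$ for all $v\in Gv_0$. By counting, the germs $y_v$ form a full grand orbit of $R$. The statement on grand orbits follows from \eqref{saturation_eqn}, transported to any generic point. Lemma~\ref{time_lem}(2) gives $d=(\deg R)^k$. Finally, for $ir\geq m_0$,
\[
R^i\circ\pi\circ F=R^i\circ y_{tv_0}=y_{tv_{ir}}=y_{v_{(i+k)r}}=R^k\circ R^i\circ\pi.
\]

\noindent\textbf{Case (C).} The element $t$ preserves types, so $\ell=2k$ for some $k$. Lemma~\ref{time_lem}(2) gives $d=((p-1)(q-1))^k$. By \eqref{edge_eqn}, the germs $x_e$ form a full orbit of the pair $(P,Q)$. The statement on grand orbits again follows from \eqref{saturation_eqn}.

Take $m_0$ even, and let $\chi$ be the extension of $x_{e_{m_0}}$. Consecutive germs $x_{e_m}$ and $x_{e_{m+1}}$ are distinct. They have the same image under $Q$ when $m$ is even, and under $P$ when $m$ is odd. So $\chi\circ F=x_{e_{m_0+2k}}$ is a branch of $(\Cov^P\circ\Cov^Q)^k\circ\chi$.

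\smallskip
\noindent\textbf{Exact matings on a disk.} Now let $W_0=W_1=U$ be a conformal disk, and let $\cO=\cO_F$. Then $v_2=v(\xi)$ for some $\xi\in\cO_F$. Lemma~\ref{time_lem}(1) shows that $\ell$ divides $2$, so $k=1$.

By Lemma~\ref{extension_lem}, the germ $y_{v_m}$ extends to a map $\chi_m$ on $U$. Every path in $U$ with endpoints as in \eqref{sigma_eqn} defines an element of $E$, and this element commutes with $s$. So \eqref{equivariance_eqn} gives
\[
\chi_m\circ\xi=y_{s^m(v(\xi))}\qquad\text{for all }\xi\in\cO.
\]

Moving $z_0$ inside $U$ preserves the whole structure. So we may assume that distinct germs $y_v$ have distinct values at $z_0$. If $\chi_m(z)=\chi_m(z_0)$, then $\pi(z)$ and $\pi(z_0)$ come from the same orbit of $(P,Q)$. Hence $z=\xi(z_0)$ for some $\xi\in\cO$. The fiber of $\chi_m$ through $z_0$ is therefore
\[
\{\xi(z_0):\ s^m(v(\xi))=v_m\}.
\]
This set lies in a fiber of $\chi_{m+1}$. It also lies in a fiber of some iterate $F^i$, because it is finite and all its germs have height zero. The same holds, with the same $i$, at all but countably many points of $U$.

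Consequently, $\chi_{m+1}=f_m\circ\chi_m$ and $F^i=D_m\circ\chi_m$ for holomorphic maps $f_m,D_m$ on $\chi_m(U)$. Since $F^i$ is proper, so are $D_m$ and $\chi_m:U\to\chi_m(U)$, and hence so is $f_m:\chi_m(U)\to\chi_{m+1}(U)$. The image of a conformal disk under a proper map is a conformal disk, by the Riemann--Hurwitz formula. Comparing fibers, $f_m$ has degree $q-1$ for even $m$ and $p-1$ for odd $m$.

Put $U_1:=\chi_{m_0}(U)$, $U_2:=\chi_{m_0+1}(U)$, $f_{1,2}:=f_{m_0}$ and $f_{2,1}:=f_{m_0+1}$. By \eqref{edge_eqn}, the two maps are branches of $Q\circ P^{-1}$ and $P\circ Q^{-1}$. We have
\[
f_{2,1}\circ f_{1,2}\circ\chi_{m_0}=\chi_{m_0+2}=\chi_{m_0}\circ F.
\]
So $f_{2,1}(U_2)=U_1$, and $(\chi_{m_0},D_{m_0})$ is the required shift equivalence.
\end{proof}

\subsection{Fuchsian dynamics reverses time}

Both applications use the following lemma. Let $\Gamma$ be a non-elementary Fuchsian group. Let $\theta:\D\to S$ be a finite-to-one holomorphic map such that $\theta(u)$ and $\theta(gu)$ lie in the same grand orbit for all $u\in\D$ and $g\in\Gamma$. Transport the base point to a generic point $\theta(u_1)$ at which $\theta$ is locally invertible.

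By Baire's theorem, $(\theta,\theta\circ g)$ maps $\D$ into one of the curves of the grand orbit relation. So there are germs $\xi_g\in\cO$ with $\xi_g\circ\theta=\theta\circ g$ near $u_1$. Let $\sigma_g\in G$ be defined by the image under $\theta$ of a path from $u_1$ to $gu_1$. By \eqref{sigma_eqn},
\begin{equation}\label{right_eqn}
\sigma_g\xi_{g'}=\xi_{g'g}.
\end{equation}

\begin{lem}\label{reverse_lem}
Some $\sigma_g$ moves $\omega$. In particular, case \textup{(C)} holds.
\end{lem}
\begin{proof}
Let $g_1,g_2\in\Gamma$ generate a free group of rank two. Suppose that $\sigma_{g_1}$ and $\sigma_{g_2}$ both fix $\omega$. Then their commutator fixes $\omega$ and preserves levels, so it fixes a vertex. It therefore has finite orbits on $\cO$. But by \eqref{right_eqn}, it acts on the germs $\xi_g$ as right multiplication by an element of infinite order. These orbits are infinite because $\theta$ is finite-to-one.
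\end{proof}

\section{Matings along periodic basins}\label{period_sec}

Let $f$ be a hyperbolic polynomial with connected Julia set $J$. Let $V_j$, $j\in\Z/n$, be a cycle of bounded Fatou components of period $n$. Let $\cV$ be the union of the components that are eventually mapped into this cycle.

We use the following standard facts \cite{CG93}. The bounded Fatou components are quasidisks, and two of them share at most one boundary point. The basin of infinity is a John domain.

\begin{defn}\label{cycle_def}
We say that $f$ is \emph{algebraically mated with $\Gamma$ along the cycle} if there are a correspondence $\fC$ on $\widehat\C$ and a homeomorphism $h$ of $\widehat\C$, conformal on the Fatou components outside $\cV$, with the following properties.
\begin{enumerate}[leftmargin=8mm]
\item On $\cN:=\widehat\C-h(\cV)$, the graph of $F:=h\circ f\circ h^{-1}$ lies in $\fC$. The grand orbit under $\fC$ of each point of $\cN$ is its grand orbit under $F$.
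\item There is a proper holomorphic map $\theta:\D\to h(V_0)$ such that $\theta(u)$ and $\theta(u')$ lie in the same grand orbit if and only if $u'\in\Gamma u$.
\end{enumerate}
\end{defn}

\subsection{The obstruction}

\begin{prop}\label{obstruction_prop}
If $f$ is algebraically mated with a non-elementary Fuchsian group along a cycle of period $n$, then $n\leq2$.
\end{prop}
\begin{proof}
Let $U$ be the image under $h$ of the basin of infinity. Then $\fC$ and $F:U\to U$ form an exact algebraic mating. The set $h(\cV)$ is a union of grand orbits. So when a germ is continued within one component of $h(\cV)$, its values stay in one component.

Let $y\in\partial h(V_j)$ be generic. Since $F$ is continuous on $\cN$, a single branch $F_y$ of $\fC$ at $y$ agrees with $F$ on $\cN$ near $y$. This branch sends the adjacent part of $h(V_j)$ into a component of $h(\cV)$ whose boundary contains an arc of $\partial h(V_{j+1})$. That component must be $h(V_{j+1})$.

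Transport the base point along a path that runs in $U$ to a generic point $x\in\partial h(V_0)$, and then in $h(V_0)$ to a point $z_1=\theta(u_1)$. We claim that
\begin{equation}\label{label_eqn}
\xi(z_1)\in h(V_j)\quad\Longrightarrow\quad\hgt(\xi)\equiv j\pmod n.
\end{equation}
Indeed, suppose that $F^i\circ\xi=F^{i'}$ in $U$, so that $\hgt(\xi)=i'-i$. The same relation holds at $x$, with the branches $F_y$ in place of $F$. Evaluating it on the side of $h(V_0)$ gives $V_{j+i}=V_{i'}$, which proves the claim. For the same reason, the germ $\Phi^mo$ sends $z_1$ into $h(V_m)$.

By Lemma~\ref{reverse_lem}, some path in $h(V_0)$ defines an element $\sigma\in G$ that moves $\omega$. As the path stays in $h(V_0)$, the germ $\sigma\Phi^mo$ also sends $z_1$ into $h(V_m)$. By \eqref{label_eqn}, we get $\hgt(\sigma\Phi^mo)\equiv m\pmod n$ for all $m\geq0$. Lemma~\ref{time_lem}(3) now gives $-1\equiv1\pmod n$.
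\end{proof}

\subsection{Construction in period two}

Here we use the commensurable pair of \cite{LMM26a}, with both of its disks placed in the same sphere. The surgery is of the kind developed in \cite[\S7]{LMMN}.

Let $n=2$, write $V_2=V_0$, and let $d_j$ be the degree of $f$ on $V_j$. Put $q:=d_1+1$ and $p:=d_2+1$. The cycle contains a critical point, so $(p,q)\neq(2,2)$.

Choose a fixed point of $f^2$ on $\partial V_1$. Choose Riemann maps $\varphi_j:V_j\to\D$ that send the attracting cycle to $0$, and this fixed point and its image to $1$. In these coordinates, $f$ is a pair $\beta_{1,2},\beta_{2,1}$ as in Lemma~\ref{david_lem}. Let $\psi_1,\psi_2$ be the David homeomorphisms provided by that lemma.

Let $\mu$ be the Beltrami coefficient of $\psi_j\circ\varphi_j$ on $V_j$. On each other component of $\cV$, pull $\mu$ back by the first iterate of $f$ that lands in the cycle. Put $\mu=0$ off $\cV$.

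\begin{lem}\label{mu_lem}
There are $C,\alpha>0$ such that $\mathrm{area}\{|\mu|>1-\epsilon\}\leq Ce^{-\alpha/\epsilon}$ for small $\epsilon>0$.
\end{lem}
\begin{proof}
An estimate of this form holds on $V_j$, because $\varphi_j^{-1}$ extends quasiconformally to the plane and so distorts area by at most a power. Taking preimages under a polynomial also distorts area by at most a power. So such an estimate holds on any finite union of components of $\cV$.

Only finitely many components meet the closure of the postcritical set. Let $V'$ run through the finitely many components of $\cV$ that miss this closure, but whose images meet it. Each $\overline{V'}$ has a simply connected neighborhood free of postcritical points. Every remaining component $V''$ is mapped onto some $V'$ by an iterate of $f$, with uniformly bounded distortion by Koebe's theorem. So the estimate holds on $V''$ with a uniform exponent and with a constant proportional to $\mathrm{area}(V'')$. Summing over $V''$ proves the lemma.
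\end{proof}

By the David integrability theorem \cite{Dav88}, there is a David homeomorphism $h$ of $\widehat\C$ with coefficient $\mu$. Two homeomorphic solutions of the same David equation differ by a conformal map. Hence the maps
\[
\Psi_j:=h\circ\varphi_j^{-1}\circ\psi_j^{-1}:\D\to h(V_j)
\]
are conformal. Put $c_j:=\Psi_j(1)$ and $\Omega:=\widehat\C-\Psi_1(\overline{\cH_1})-\Psi_2(\overline{\cH_2})$. Define $F$ on $\Omega$ by
\[
F:=\begin{cases}
\Psi_2\circ\tau_{1,2}\circ\Psi_1^{-1}&\text{on }\Omega\cap h(V_1),\\
\Psi_1\circ\tau_{2,1}\circ\Psi_2^{-1}&\text{on }\Omega\cap h(V_2),\\
h\circ f\circ h^{-1}&\text{elsewhere.}
\end{cases}
\]

By Lemma~\ref{david_lem}, $F$ is continuous, and it extends continuously to $c_1$ and $c_2$, exchanging them. It is holomorphic off $h(J)$, by the invariance of $\mu$ on the strictly preperiodic components. It is injective near each point of $h(J)\cap\Omega$, because $f$ has no critical point on $J$ and the maps $\tau_{1,2},\tau_{2,1}$ are locally injective near the circle. The David image of the boundary of a John domain is locally conformally removable \cite[\S2]{LMMN}. So $F$ is meromorphic on $\Omega$.

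\begin{prop}\label{existence_prop}
Let $\fC$ be the closure of the union of the graph of $F$ and its image under $(z,w)\mapsto(w,z)$. Then $\fC$ is an algebraic curve, and it mates $f$ with the $(p,q,\infty)$-triangle group along the cycle.
\end{prop}
\begin{proof}
Consider $h(V_1)\times h(V_2)$ and the proper holomorphic map
\begin{equation}\label{lift_eqn}
u\mapsto\big(\Psi_1\theta_1(u),\Psi_2\theta_2(u)\big),\qquad u\in\D.
\end{equation}
In this product, the graph of $F$ is the image of $\mathscr H_2$, and the reflected graph is the image of $\mathscr H_1$. So the two are welded along $I$, and $\fC$ is the image of the whole disk. This is an analytic set. The same holds in $h(V_2)\times h(V_1)$.

Outside these two products and away from $(c_1,c_2)$ and $(c_2,c_1)$, the set $\fC$ is locally a union of at most two holomorphic graphs. By the Remmert--Stein theorem, $\fC$ is also analytic at the two remaining points. By Chow's theorem, it is algebraic.

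The steps from a point of $\cN$ lead to its image and its preimages under $F$. This gives Definition~\ref{cycle_def}(1). On the strictly preperiodic components of $h(\cV)$, the map $F$ is single-valued. So a chain of steps that leaves the cycle can only return to the point where it left. On the cycle, \eqref{lift_eqn} shows that the steps change $u$ by powers of $a$ and of $b$. This gives Definition~\ref{cycle_def}(2), with $\theta=\Psi_2\circ\theta_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{period_thm}]
Propositions~\ref{obstruction_prop} and~\ref{existence_prop} cover all periods $n\geq2$.

For $n=1$, let $\beta$ be the normalized Blaschke product of $f$ on $V_1=V_0$. Take $p=\deg\beta+1$ and $q=2$. Lemma~\ref{david_lem}, with $\beta_{1,2}=\mathrm{id}$ and $\beta_{2,1}=\beta$, gives a David conjugacy from $\beta$ to $A_1$. Repeat the construction with $F=\Psi_1\circ A_1\circ\Psi_1^{-1}$ on $\Omega\cap h(V_1)$. The map \eqref{lift_eqn} becomes $u\mapsto(\Psi_1\theta_1(u),\Psi_1\theta_1(bu))$, and the rest is unchanged.
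\end{proof}

\section{Algebraicity detects factorization}\label{factor_sec}

Let $p,q\geq3$, and let $F$ be a conformal mating of $A_1$ and $B$. We keep the notation of Sections~\ref{triangle_subsec} and~\ref{commensurable_subsec}, and put $\theta:=\Psi\circ\theta_1$. We call $F$ \emph{algebraic} if its graph over $U^-$ lies in an irreducible algebraic curve $\fC$. We first check that no rogue branches can occur.

\begin{lem}\label{exact_lem}
If $F$ is algebraic, then $(\fC,F|_{U^-})$ is an exact algebraic mating. At a generic point of $U^+$, the germs of the grand orbit relation are exactly the branches of $\theta\circ g\circ\theta^{-1}$, $g\in\Gamma$.
\end{lem}
\begin{proof}
Call a germ \emph{tame} if it is a branch of some $F^{-i}\circ F^j$ at a point of $U^-$, or a branch of some $\theta\circ g\circ\theta^{-1}$ at a point of $U^+$. Tameness is preserved by composition, by inversion, and by continuation inside $U^-$ or $U^+$.

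At all but countably many $x\in\Lambda$, the branches of $F^{-i}\circ F^j$ that preserve $\Lambda$ are holomorphic near $x$. By Lemma~\ref{coding_lem}, their restrictions to the side of $U^+$ are exactly the branches of the maps $\theta\circ g\circ\theta^{-1}$. Here we use that any two rays in $T_\Gamma$ towards the same end merge. Their restrictions to the other side are exactly the tame germs on that side.

Let $\Delta$ be a Jordan domain over which $\fC$ is unramified, and which $\Lambda$ cuts into two connected halves. By the previous paragraph and the identity theorem, a branch of $\fC$ over $\Delta$ is tame on one half if and only if it is tame on the other. The curve $\fC$ is irreducible and has the tame branch $F$. So all its branches are tame, and both assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{factor_thm}]
Normalize $B$ to fix $0$ and $1$, where $1$ is the point glued to $\Psi(1)$. If $B$ factors as stated, then the factors can also be normalized to fix $0$ and $1$. The mating of Theorem~\ref{lmm_thm} has a removable curve, so it is M\"obius conjugate to $F$. Hence $F$ is algebraic.

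Conversely, suppose that $F$ is algebraic. Transport the base point from $U^-$ to $U^+$, crossing $\Lambda$ once at a generic point. By Lemma~\ref{exact_lem}, we can identify $\cO$ with the set of translates of $\Pi_1$, by $\xi_g\leftrightarrow g^{-1}\Pi_1$. By \eqref{right_eqn}, the map $g\mapsto\sigma_{g^{-1}}$ embeds $\Gamma$ in $G$, with its usual action on these translates. By Lemma~\ref{reverse_lem}, we are in case (C).

\smallskip
\noindent\textbf{Identifying the tree.} We show that $T=T_\Gamma$. The group $\Gamma$ acts on $T$ with finite stabilizers, and it is transitive on the vertices of type $1$. The stabilizer of $v_0$ contains the maximal finite subgroup $\langle a\rangle$, so it equals $\langle a\rangle$. Thus $v$ is a bijection from $\cO$ to the vertices of type $1$.

Since $\Gamma$ is generated by torsion elements, $\Gamma\backslash T$ is a tree. It has only one vertex of type $1$, so it is a star. Hence the stabilizer $\Gamma_w$ of a vertex $w$ of type $2$ is transitive on the edges at $w$. In particular, it fixes no vertex of type $1$. So $\Gamma_w$ is a non-trivial subgroup of a conjugate of $\langle b\rangle$, and all edge stabilizers are trivial.

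It follows that $\Gamma$ is the free product of $\langle a\rangle$ with one such group for each leaf of the star. By the uniqueness of free product decompositions, there is only one leaf, and $\Gamma=\langle a\rangle*g\langle b\rangle g^{-1}$ for some $g$. The stabilizers of two vertices of $T_\Gamma$ generate $\Gamma$ only if the vertices are adjacent. So $T$ is the Bass--Serre tree $T_\Gamma$.

\smallskip
\noindent\textbf{Factoring the Blaschke product.} By Lemma~\ref{coding_lem}, we now have $\Phi=s^2$ on $\cO$. The set $\Phi^{-1}(o)=s^{-2}(v_0)$ is partitioned by $s$ into $p-1$ blocks of size $q-1$. The group $E_o$ commutes with $s$, so it permutes these blocks.

Return to the base point in $U^-$. There, $\Phi^{-1}(o)$ is the set of inverse branches of $F|_{U^-}$. By Lemma~\ref{continuation_lem}, loops in $U^-$ act through $E_o$. So the monodromy group of $B:\D\to\D$ preserves a system of $p-1$ blocks of size $q-1$. The corresponding intermediate branched cover is a proper image of $\D$, and hence is a disk. Therefore $B=\beta_{2,1}\circ\beta_{1,2}$, where the factors are Blaschke products of degrees $p-1$ and $q-1$.
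\end{proof}

\begin{remark}
1) Normalized Blaschke products of degree $(p-1)(q-1)$ form a space of real dimension $2(p-1)(q-1)-2$. Those that factor as in Theorem~\ref{factor_thm} have real codimension $2(p-2)(q-2)>0$.

2) In the setting of Theorem~\ref{period_thm}, the iterate $f^n$ can always be algebraically mated with a Hecke group along $V_0$. For $n\geq3$, it is the passage from $f^n$ to its root $f$ that is obstructed.

3) The Main Theorem does not cover maps $F$ whose domains $W_m$ cannot be chosen connected. This happens, for example, when a critical orbit of a pinched polynomial-like map lands on the pinch point. Connectedness is used to produce the transitive group $E$, and we do not know what replaces the classification without it.
\end{remark}

\end{document}
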